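\documentclass[11pt,reqno]{amsart}

\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,mathtools}
\usepackage{microtype}
\usepackage[hidelinks]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\NN}{\mathbb Z_{\ge0}}
\newcommand{\ind}{\mathbf 1}
\newcommand{\bP}{\mathbf P}
\newcommand{\step}{\mathsf s}
\newcommand{\distq}{\mathsf d_q}
\newcommand{\DD}{\mathsf D}
\newcommand{\hh}{\mathfrak h}
\newcommand{\TV}{d_{\mathrm{TV}}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Tr}{Tr}

\allowdisplaybreaks[1]
\title[Rarefaction fans of ASEP and TASEP]{Rarefaction fans of ASEP and TASEP coincide in total variation}
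\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that, inside a rarefaction fan, ASEP at a large time cannot be distinguished from TASEP started from the step. For every asymmetry, every initial configuration producing a fan, and every window of macroscopic length in the interior of the fan, the total variation distance between the two height functions tends to zero. As an application, we express the distribution of a second-class particle in ASEP through exponential last-passage percolation, with an error that vanishes uniformly over nondegenerate initial conditions.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{sec:intro}

\subsection{The model}

The asymmetric simple exclusion process (ASEP) with parameter $0\le q<1$ is the Markov process on $\{0,1\}^{\ZZ}$ in which each pair $10$ of neighboring sites turns into $01$ at rate $1$, and each pair $01$ turns into $10$ at rate $q$; see Liggett~\cite{Liggett}. Ones are particles and zeros are holes. The case $q=0$ is called TASEP. We record the state by a height function $h$ with $h(x-1)-h(x)=\eta(x)$. Initially $h(0)=0$, and $h(x)$ goes up (down) by one when a particle crosses the bond $(x,x+1)$ to the right (left).

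Set $\gamma=1-q$. \emph{Throughout the paper, a subscript $t$ refers to the time $t/\gamma$.} We write $h_t^{q,\zeta}$ for the height function of ASEP started from $\zeta$. For the step configuration $\step(y)=\ind_{\{y\le0\}}$, we write $h_t^q$ for the height function and $\eta_t^q$ for the configuration.

With this convention the hydrodynamic limit does not depend on $q$; see Rost~\cite{Rost}, Andjel--Vares~\cite{AndjelVares} and Benassi--Fouque~\cite{BenassiFouque}. If the initial densities to the left and to the right of the origin are $p_L>p_R$, a rarefaction fan fills the region $1-2p_L<x/t<1-2p_R$.

The finer behavior of TASEP is well understood, because it is equivalent to exponential last-passage percolation and is governed by determinantal processes. Johansson~\cite{Johansson} found the one-point fluctuations in the fan, and Matetski--Quastel--Remenik~\cite{MQR} found the scaling limit for general initial data. Bal\'azs--Busani--Sepp\"al\"ainen~\cite{BBS} showed that increments of last-passage times are close in total variation to stationary ones on scales $o(t^{2/3})$.

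For $q>0$, such results have been obtained one at a time and by other methods. Tracy--Widom~\cite{TracyWidom} proved the one-point limit theorem. Corwin--Dimitrov~\cite{CorwinDimitrov} proved tightness on the scale $t^{2/3}$, using a Gibbsian line ensemble. Convergence of the height profile on that scale is due to Quastel--Sarkar~\cite{QuastelSarkar} and Aggarwal--Corwin--Hegde~\cite{ACH}.

There are also exact relations between the two cases. Borodin~\cite{Borodin} matched a one-point transform of the stochastic six-vertex model with an average over a Schur measure, and asked about a many-point extension. Borodin--Olshanski~\cite{BorodinOlshanski} carried the matching over to ASEP, and Imamura--Mucciconi--Sasamoto~\cite{IMS} related one-point laws to periodic Schur measures. The many-point identity of Borodin--Bufetov--Wheeler~\cite{BBW} involves a Hall--Littlewood process, which is not determinantal.

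Our starting point is the work of Bufetov--Dordzhiev~\cite{BD}. They introduced a random oriented distance between configurations and proved a duality for it. With it they showed that the limiting speed of a second-class particle in a fan has a law that depends on $q$ and on the individual sites of the initial configuration.

The aim of this paper is to show that \emph{the fan itself remembers neither}. The comparisons between ASEP and TASEP listed above concern one site, a bounded window, or a rescaled profile. Our main result, Theorem~\ref{thm:intro-main}, says that the two height functions can be made exactly equal, with high probability, on a window of length proportional to $t$. The first step towards it is a coupling with a bounded number of discrepancies (Theorem~\ref{thm:intro-coupling}). We then return to second-class particles in Theorem~\ref{thm:intro-second}.

\subsection{Coupling with TASEP}

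\begin{theorem}[Theorem~\ref{thm:coupling}]\label{thm:intro-coupling}
Let $0<q<1$. For each $t>0$ there is a coupling of $\eta_t^q$ and $\eta_t^0$ such that $h_t^q\ge h_t^0$ and, for every $0<a<1$,
\[
\EE\,\#\{y:\ |y|\le at,\ \eta_t^q(y)\ne\eta_t^0(y)\}\le C(q,a).
\]
\end{theorem}

The bound does not depend on $t$. We obtain the coupling from a many-point version of Borodin's matching, in which the whole six-vertex profile is sampled from a Schur process (Theorem~\ref{thm:schur}).

\subsection{Rarefaction fan}

Let $\zeta\in\{0,1\}^{\ZZ}$ be deterministic, and suppose that
\begin{equation}\label{eq:densities}
\liminf_{n\to\infty}\frac1n\sum_{j=1}^n\zeta(-j)\ge p_L,\qquad
\limsup_{n\to\infty}\frac1n\sum_{j=1}^n\zeta(j)\le p_R,\qquad 0\le p_R<p_L\le1 .
\end{equation}
We write $\TV$ for the total variation distance between the laws of two random objects.

\begin{theorem}[Theorem~\ref{thm:main}]\label{thm:intro-main}
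Let $0\le q<1$, assume \eqref{eq:densities}, and let $1-2p_L<a<b<1-2p_R$. Put $I_t=[at,bt]\cap\ZZ$. Then
\[
\lim_{t\to\infty}\TV\bigl(h_t^{q,\zeta}|_{I_t},\ h_t^0|_{I_t}\bigr)=0 .
\]
\end{theorem}

Consequently, every limit theorem in distribution for a statistic of the step TASEP in $I_t$ holds for ASEP started from $\zeta$, with the same normalization. The statistic need not be continuous in any sense, and it may involve all the sites of the window. The Tracy--Widom and Airy$_2$ limits are special cases. Local limit theorems, joint laws in different directions, and extremes over the window transfer in the same way. In statistical terms, no test based on the window can recover anything about $q$ or $\zeta$. The edges of the fan must be excluded; see Remark~\ref{rem:edge}.

To pass from Theorem~\ref{thm:intro-coupling} to Theorem~\ref{thm:intro-main}, we show that a bounded number of discrepancies cannot be detected, wherever they are placed. The duality of \cite{BD} represents the height function as a random path lying below a second, hidden path. The two paths come close only in a bounded number of macroscopic locations, and we prove that these contacts are asymptotically independent of the first path. As a result, a bounded modification multiplies the probability of a typical configuration by at least an explicit factor, which is the same for all $q$ (Theorem~\ref{thm:tolerant}). This forces the likelihood ratio of the two laws to be asymptotically constant.

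\subsection{Second-class particle}

Let $Q_\zeta(s)$ be the position at time $s$ of a second-class particle started at the origin in the background $\zeta\in\{0,1\}^{\ZZ\setminus\{0\}}$. For TASEP, Ferrari--Pimentel~\cite{FerrariPimentel} represented it through last-passage percolation. As noted in \cite{BD}, no such representation is known for $q>0$. The substitute found there is the formula
\begin{equation}\label{eq:BD}
\PP\bigl(Q_\zeta(t/\gamma)\le x\bigr)=\EE\,\mathcal K_{q,\zeta}\bigl(\eta_t^q(\cdot-x)\bigr),
\end{equation}
with an explicit functional $\mathcal K_{q,\zeta}$ that we recall in Section~\ref{sec:second}. Its right-hand side still involves ASEP.

For $0<\delta<1/2$, let $\mathcal Z_{\delta,t}$ be the set of backgrounds with at least $\delta^2t$ particles in every interval of $\lfloor\delta t\rfloor$ sites of $[-2t,-1]$, and at least $\delta^2t$ holes in every such interval of $[1,2t]$.

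\begin{theorem}[Theorem~\ref{thm:second}]\label{thm:intro-second}
Let $0<q<1$. As $t\to\infty$, uniformly in $\zeta\in\mathcal Z_{\delta,t}$ and $|x|\le(1-2\delta)t$,
\[
\PP\bigl(Q_\zeta(t/\gamma)\le x\bigr)=\EE\,\mathcal K_{q,\zeta}\bigl(\eta_t^0(\cdot-x)\bigr)+o(1).
\]
\end{theorem}

Here $\eta_t^0$ encodes the set of points whose exponential last-passage time is at most $t$. A fixed background with densities $p_L>\delta$ and $p_R<1-\delta$ lies in $\mathcal Z_{\delta,t}$ for large $t$. Hence the theorem covers fans, equal densities and shocks at once, on whatever scale the particle fluctuates.

\textbf{Further questions.} Our proof of Theorem~\ref{thm:intro-main} gives no rate of convergence. It also does not address several observation times, or regions outside the fan.

\section{Preliminaries}\label{sec:prelim}

Constants $c,C>0$ may change from line to line and never depend on $t$. We write w.h.p.\ for ``with probability tending to one as $t\to\infty$'', and we set $0^0=1$.

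\subsection{Time reversal}

Let $\Omega$ be the set of configurations obtained from $\step$ by finitely many jumps. For $\eta\in\Omega$ put $h_\eta(x)=\sum_{y>x}\eta(y)$ and $|\eta|=\sum_x(h_\eta(x)-h_\step(x))$. We order $\Omega$ by setting $\eta\le\xi$ if $h_\eta\le h_\xi$. The smallest element is $\step$.

In the basic coupling, all copies of the process use the same Poisson clocks. This coupling preserves the order of height functions and the sitewise order of configurations. It never increases the number of discrepancies.

Let $P_t$ be the transition matrix of ASEP on $\Omega$ over the time $t/\gamma$, and let $P_t^*$ be the same matrix with the rates $1$ and $q$ interchanged. Every $\eta\in\Omega$ has exactly one more pair $10$ than pairs $01$. Its total jump rate under $P$ therefore exceeds that under $P^*$ by $\gamma$. Reversing trajectories gives
\begin{equation}\label{eq:reversal}
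P_t(\kappa,\eta)=e^{-t}P_t^*(\eta,\kappa).
\end{equation}
Since $P_t^*$ preserves monotone functions, we obtain the following.

\begin{lemma}\label{lem:monotone}
If $\nu\ge0$ is a finitely supported nonincreasing function on $\Omega$, then $\nu P_t$ is nonincreasing. In particular, $\eta\mapsto\PP(\eta_t^q=\eta)$ is nonincreasing.
\end{lemma}

\subsection{Oriented distance}

We recall the construction of \cite[Section~3]{BD}. Let $g$ be a path with $g_0=0$ and increments in $\{-1,0,1\}$. Its \emph{scan} starts at $Z_0=0$. At an up-step from $g_j$, the scan increases by one with probability $q^{Z_j-g_j}$, and at other steps it does not move. One always has $Z_j\ge\max_{i\le j}g_i$. For configurations $\eta,\xi$ on a finite interval, the oriented distance $\distq(\eta,\xi)$ is the final value of the scan of the path with increments $\xi(y)-\eta(y)$, read from right to left. In particular, $\distq(\eta,\ind_{\{\cdot>x\}})$ is the number of holes of $\eta$ to the right of $x$.

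On the same interval, let $\eta_t$ be ASEP started from $\eta$, and let $\xi_t^*$ be the process with interchanged rates started from $\xi$. By \cite[Theorem~3.8]{BD},
\begin{equation}\label{eq:duality}
\distq(\eta_t,\xi)\overset{\mathrm d}=\distq(\eta,\xi_t^*).
\end{equation}
This is stated there for $q>0$ and extends to $q=0$ by continuity.

For $\eta,\xi\in\Omega$ define
\begin{equation}\label{eq:W}
W(\eta,\xi)=\PP(\distq(\xi,\eta)=0)
=\ind_{\{\eta\le\xi\}}\prod_{y:\ \eta(y)=1,\ \xi(y)=0}\bigl(1-q^{h_\xi(y)-h_\eta(y)}\bigr),
\end{equation}
and put $(W\nu)(\eta)=\sum_\xi W(\eta,\xi)\nu(\xi)$. Letting the interval in \eqref{eq:duality} grow, we get
\[
\sum_\xi P_t(\kappa,\xi)W(\eta,\xi)=\sum_{\eta'}P_t^*(\eta,\eta')W(\eta',\kappa).
\]
By \eqref{eq:reversal}, this means that for finitely supported $\nu$,
\begin{equation}\label{eq:intertwining}
(W\nu)P_t=e^{-t}\,W(\nu P_t).
\end{equation}

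\subsection{Limit shape}

Let $\hh(v)=(1-v)^2/4$ for $|v|\le1$ and $\hh(v)=\max(-v,0)$ otherwise. The density is $\rho=-\hh'$, so $\rho(v)=(1-v)/2$ on $[-1,1]$. For every $\eps>0$,
\begin{equation}\label{eq:LD}
\PP\Bigl(\sup_x|h_t^q(x)-t\hh(x/t)|>\eps t\Bigr)\le Ce^{-ct}.
\end{equation}
Since $h(x)$ and $h(x)+x$ are monotone and nonnegative, it suffices to know this at finitely many points $x=\lfloor vt\rfloor$ with $|v|<1$. For $q=0$ that is the large deviation bound for last-passage times in \cite{Johansson}. For $q>0$ it follows from \eqref{eq:height-tail} below, whose proof does not use \eqref{eq:LD}.

\section{The six-vertex model and the Schur process}\label{sec:schur}

In this section $0<q<1$.

\subsection{Statement of the result}

Consider the stochastic six-vertex model \cite{BCG} with $m$ rows and $n$ columns. A path enters every row from the left, and none enters from below. Column $i$ has a parameter $x_i\in(0,1)$, and we set $b_i=(1-x_i)/(1-qx_i)$. A path arriving alone at a vertex of column $i$ goes straight with probability $b_i$ if it is horizontal and $qb_i$ if it is vertical, and turns otherwise. Two paths arriving together leave along both outgoing edges. Let $\omega_i\in\{0,1\}$ be the number of paths leaving the top of column $i$.

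The Schur process \cite{OkounkovReshetikhin} is the measure on interlacing chains of partitions $\Lambda=(\varnothing=\lambda^0\prec\lambda^1\prec\dots\prec\lambda^n)$ given by
\[
\PP(\Lambda)=x^\Lambda\,s_{\lambda^n}(1^m)\prod_{i=1}^n(1-x_i)^m,\qquad
x^\Lambda=\prod_{i=1}^nx_i^{|\lambda^i|-|\lambda^{i-1}|}.
\]
It does not depend on $q$. We write $\lambda'$ for the transposed partition and $\ell(\lambda)=\lambda_1'$.

Given $\lambda$, sample a semistandard tableau of shape $\lambda'$ with probability proportional to $\prod q^{j-1}$, the product being over its entries $j\in\{1,2,\dots\}$. Let $\chi_\lambda$ be the number of entries larger than $1$ in its first row. Thus the tableau contains $\ell(\lambda)-\chi_\lambda$ ones.

\begin{theorem}\label{thm:schur}
There is a coupling of $\omega$ and $\Lambda$ such that, for every $k\le n$, the conditional law of $\omega_1+\dots+\omega_k$ given the whole chain $\Lambda$ is the law of $\ell(\lambda^k)-\chi_{\lambda^k}$.
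\end{theorem}

We construct the conditional law of $\omega$ by looking at a tensor product of modules through its highest weights and through its weights. This idea comes from the quantum random walks of Biane~\cite{Biane}; see Izumi~\cite{Izumi} and Chapon--Chhaibi~\cite{ChaponChhaibi} for deformed versions. We then identify the law of $\omega$ by exchange relations, a standard device in the study of ASEP (see, e.g., Cantini--de~Gier--Wheeler~\cite{CdGW}).

\subsection{The kernel}

Fix $N$, and let $\mathcal U$ be the quantum group $U_{q^{1/2}}(\mathfrak{gl}_N)$. It has self-adjoint weight operators $\epsilon_1,\dots,\epsilon_N$ and generators $E_j$, $F_j=E_j^*$. We use the coproduct
\[
\Delta(E_j)=E_j\otimes k_j^{-1}+k_j\otimes E_j,\qquad k_j=q^{(\epsilon_j-\epsilon_{j+1})/4}.
\]
Polynomial modules are unitary, and so are their tensor products with the product inner product. Characters, tensor product multiplicities and branching rules are the classical ones. For these facts see Klimyk--Schm\"udgen~\cite{KS}.

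For $\lambda_1\le N$, let $L_\lambda$ be the irreducible module with highest weight $\lambda'$. Put $V_a=L_{(a)}$ and $V=\bigoplus_{a=0}^NV_a$. On $V$, the operator $\epsilon_1$ has eigenvalues $0$ and $1$. Set
\[
\DD=q^{\sum_j(j-1)\epsilon_j},\qquad d_\lambda=\Tr_{L_\lambda}\DD=s_{\lambda'}(1,q,\dots,q^{N-1}).
\]
By the Pieri rule, $V^{\otimes n}$ is an orthogonal sum of irreducible submodules indexed by the chains $\Lambda$ with $\lambda_1^n\le N$. Let $P_\Lambda$ be the corresponding orthogonal projections. For $\omega\in\{0,1\}^n$, let $p_\omega$ be the projection onto the subspace where $\epsilon_1=\omega_i$ in the $i$th factor for each $i$. Define
\[
\Gamma_N(\Lambda,\omega)=\Tr(\DD P_\Lambda p_\omega)/d_{\lambda^n}.
\]
The positive operator $\DD$ commutes with both projections. Hence $\Gamma_N\ge0$, and $\Gamma_N(\Lambda,\cdot)$ is a probability measure.

\begin{lemma}\label{lem:marginal}
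Under $\Gamma_N(\Lambda,\cdot)$, the sum $\omega_1+\dots+\omega_k$ equals $r$ with probability
$\Tr_{L_{\lambda^k}}(\DD\ind_{\{\epsilon_1=r\}})/d_{\lambda^k}$.
\end{lemma}

\begin{proof}
For $k=n$ this is the definition. For $k<n$ we use the usual property of the quantum trace: if $X$ is a self-adjoint intertwiner of $L\otimes V$, then $Y=\Tr_V[(1\otimes\DD)X]$ is an intertwiner of $L$. To check it in our conventions, multiply $[\Delta(E_j),X]=0$ on the left by $1\otimes\DD k_j$ and take the partial trace. The terms with $E_j\otimes k_j^{-1}$ give $[E_j,Y]$. The other two cancel, because $X$ commutes with $k_j\otimes k_j$ and $\DD k_jE_j=k_j^{-1}E_j\DD k_j^2$. Finally, $Y$ is self-adjoint and preserves weights.

Apply this to the projection of $L_{\lambda^{n-1}}\otimes V$ onto $L_{\lambda^n}$. By Schur's lemma $Y$ is a scalar, and taking the trace against $\DD$ shows that it equals $d_{\lambda^n}/d_{\lambda^{n-1}}$. Thus summing $\Gamma_N$ over $\omega_n$ gives the kernel of the shortened chain, and we conclude by induction.
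\end{proof}

\subsection{Exchange relations}

Let $\Psi_\omega(x_1,\dots,x_n)$ be functions indexed by $\omega\in\{0,1\}^n$. Fix $i$ and all entries of $\omega$ other than $\omega_i,\omega_{i+1}$, and display only these two. We say that $\Psi$ satisfies the \emph{exchange relations} if, for every such choice,
\begin{equation}\label{eq:exchange}
\Psi_{10}+\Psi_{01}\quad\text{and}\quad\frac{\Psi_{10}}{x_i}+q\,\frac{\Psi_{01}}{x_{i+1}}
\quad\text{are symmetric in }x_i,x_{i+1}.
\end{equation}
The law of $\omega$ in the six-vertex model has this property. Indeed, by the Yang--Baxter equation, interchanging $x_i$ and $x_{i+1}$ preserves $\Psi_{10}+\Psi_{01}$ and replaces $\Psi_{10}$ by
\[
\frac{(1-q)x_{i+1}\Psi_{10}+q(x_i-x_{i+1})\Psi_{01}}{x_i-qx_{i+1}},
\]
and this is equivalent to \eqref{eq:exchange}.

\begin{lemma}\label{lem:exchange}
Let $|\lambda|<N$. The polynomials
$\Psi_\omega=\sum_{\Lambda:\ \lambda^n=\lambda}x^\Lambda\,\Gamma_N(\Lambda,\omega)$
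satisfy \eqref{eq:exchange}.
\end{lemma}

\begin{proof}
We have $d_\lambda\Psi_\omega=\Tr(x^{\deg}\DD P_\lambda p_\omega)$. Here $P_\lambda$ is the isotypic projection, and $x^{\deg}$ acts on $V_{a_1}\otimes\dots\otimes V_{a_n}$ by $\prod x_j^{a_j}$. Trace out all factors except the $i$th and the $(i+1)$st. This gives an operator $X$ on $V\otimes V$, not depending on $x_i,x_{i+1}$, such that
\[
d_\lambda\Psi_{\omega_i\omega_{i+1}}=\sum_{a,b}x_i^ax_{i+1}^b\Tr_{V_a\otimes V_b}(Xp_{\omega_i\omega_{i+1}}).
\]
Every intertwiner of $V\otimes V$ commutes with $P_\lambda$ and $\DD$, and hence with $X$.

The module $V_a\otimes V_b$ contains $L_\sigma$ once for each $\sigma=(\sigma_1,\sigma_2)$ with $|\sigma|=a+b$ and $\sigma_2\le a\le\sigma_1$. This condition is symmetric in $a,b$. Identify all copies of $L_\sigma$ by unitary intertwiners. Then $X$ acts on each copy by the same operator $X_\sigma$, and only $|\sigma|\le|\lambda|$ contribute. Since $p_{10}+p_{01}=\ind_{\{\epsilon_1=1\}}$, the first relation follows.

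Let $\mathcal U'$ be the subalgebra corresponding to the indices $2,\dots,N$, and denote its modules by $L'_\nu$ and $V'_a$. The subspace $\{\epsilon_1=1\}$ of $L_\sigma$ is the sum of the $L'_\nu$ with $\nu$ obtained from $\sigma$ by removing a box. Let $\Pi_{\sigma\nu}$ be the projections onto these summands. The operators $p_{10},p_{01}$ commute with $\mathcal U'$. Their compressions to the copy of $L_\sigma$ in $V_a\otimes V_{|\sigma|-a}$ therefore have the form
\[
\sum_\nu\alpha_{\sigma\nu}(a)\Pi_{\sigma\nu},\qquad
\sum_\nu\beta_{\sigma\nu}(a)\Pi_{\sigma\nu},\qquad
\alpha_{\sigma\nu}(a)+\beta_{\sigma\nu}(a)=1 .
\]
For $a\notin[\sigma_2,\sigma_1]$, put $\alpha_{\sigma\nu}(a)=\beta_{\sigma\nu}(a)=0$. The coefficient of $x_i^ax_{i+1}^b$ in the second expression in \eqref{eq:exchange} is
\[
\frac1{d_\lambda}\sum_{\nu:\ |\nu|=a+b}\ \sum_\sigma\Tr(X_\sigma\Pi_{\sigma\nu})\,c_{\sigma\nu}(a),\qquad
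c_{\sigma\nu}(a)=\alpha_{\sigma\nu}(a+1)+q\beta_{\sigma\nu}(a).
\]
It suffices to show that $c_{\sigma\nu}$ is constant on $[\nu_2,\nu_1]$ and vanishes elsewhere.

Let $a+b=|\nu|$. The range of $p_{10}$ in $V_{a+1}\otimes V_b$ and the range of $p_{01}$ in $V_a\otimes V_{b+1}$ are both isomorphic to $V'_a\otimes V'_b$. Counting the multiplicity of $L'_\nu$ in them gives
\begin{equation}\label{eq:sum-rule}
\sum_\sigma\alpha_{\sigma\nu}(a+1)=\sum_\sigma\beta_{\sigma\nu}(a)=\ind_{\{\nu_2\le a\le\nu_1\}}.
\end{equation}
The sums run over $\nu^+=(\nu_1+1,\nu_2)$ and, if it is a partition, $(\nu_1,\nu_2+1)$. All terms are nonnegative, so $c_{\sigma\nu}$ vanishes outside $[\nu_2,\nu_1]$.

Next, Lemma~\ref{lem:marginal} with $n=2$ and $k=1$ gives, for $\sigma_2\le a\le\sigma_1$,
\begin{equation}\label{eq:trace-rule}
\sum_\nu\alpha_{\sigma\nu}(a)\Tr(\DD\Pi_{\sigma\nu})+\Tr_{L_\sigma}(\DD\ind_{\{\epsilon_1=2\}})
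=d_\sigma\frac{1-q^a}{1-q^N}.
\end{equation}
We claim that $\alpha_{\sigma\nu}(a)$ is an affine function of $q^a$ on $[\sigma_2,\sigma_1]$. We use induction on $\sigma_2$ with $|\sigma|$ fixed. For $\nu=(\sigma_1,\sigma_2-1)$, the rule \eqref{eq:sum-rule} gives $\alpha_{\sigma\nu}(a)=1-\alpha_{\nu^+\nu}(a)$, and the induction hypothesis applies to $\nu^+$. The only other possibility is $\nu=(\sigma_1-1,\sigma_2)$, and for it the claim now follows from \eqref{eq:trace-rule}.

Write $\alpha_{\nu^+\nu}(a)=A+Bq^a$ on $[\nu_2,\nu_1+1]$. For $\nu_2\le a\le\nu_1$ we get
\[
c_{\nu^+\nu}(a)=A+Bq^{a+1}+q(1-A-Bq^a)=A+q-qA .
\]
By \eqref{eq:sum-rule}, $\sum_\sigma c_{\sigma\nu}(a)=1+q$ on this range. So the other coefficient is constant as well.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:schur}}

Choose a subsequence of $N\to\infty$ along which $\Gamma_N(\Lambda,\omega)$ converges to a limit $\Gamma(\Lambda,\omega)$ for all $\Lambda,\omega$. Sample $\Lambda$ from the Schur process, and then $\omega$ from $\Gamma(\Lambda,\cdot)$. Weights of $L_\lambda$ are counted by tableaux of shape $\lambda'$, so Lemma~\ref{lem:marginal} gives the required conditional laws. It remains to identify the law of $\omega$.

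By Lemma~\ref{lem:exchange}, this law satisfies \eqref{eq:exchange}. A random tableau of shape $\lambda'$ has no ones with probability $q^{|\lambda|}$. The Cauchy identity then gives
\begin{equation}\label{eq:zeros}
\PP(\omega_1=\dots=\omega_k=0)=\EE q^{|\lambda^k|}=\prod_{i\le k}b_i^m .
\end{equation}
The six-vertex model gives the same value, since there the event means that no path turns in the first $k$ columns.

Let $\Psi$ be the difference of the two laws. We prove that $\Psi_\omega=0$ by induction on the number $r$ of ones in $\omega$. By \eqref{eq:zeros} with $k=n-r$ and the induction hypothesis, $\Psi_{0^{n-r}1^r}=0$. If $\Psi_{01}=0$, then both $\Psi_{10}$ and $\Psi_{10}/x_i$ are symmetric in $x_i,x_{i+1}$. Hence $\Psi_{10}=0$ for $x_i\ne x_{i+1}$, and everywhere by continuity. Every word with $r$ ones is reached from $0^{n-r}1^r$ by moves $01\to10$. \qed

\section{Coupling ASEP with TASEP}\label{sec:coupling}

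\subsection{Statement of the result}

\begin{theorem}\label{thm:coupling}
Let $0<q<1$. For each $t>0$ there is a coupling with $h_t^q\ge h_t^0$ such that
\begin{align}
\PP\bigl(h_t^q(x)-h_t^0(x)\ge k\bigr)&\le C(q)\,q^k,&&x\in\ZZ,\ k\ge0,\label{eq:height-tail}\\
\sum_{|y|\le at}\PP\bigl(\eta_t^q(y)\ne\eta_t^0(y)\bigr)&\le C(q,a),&&0<a<1.\label{eq:hamming}
\end{align}
\end{theorem}

Put $g(\lambda)=\lambda_1'-\lambda_2'$. We show that the mean of $\chi_\lambda$ is almost constant when $g(\lambda)$ is large, and that $g$ is rarely small. Throughout this section we take $n=2m$ and $x_i=u=1-t/m$, and we let $m\to\infty$ with $t$ fixed.

\subsection{Technical estimates}

Let $\chi$ have the law $\PP(\chi=k)=(q;q)_\infty\,q^k/(q;q)_k$, where $(q;q)_k=\prod_{j=1}^k(1-q^j)$.

\begin{lemma}\label{lem:chi}
The law of $\chi_\lambda$ is that of $\chi$ conditioned on an event containing $\{\chi\le g(\lambda)\}$. In particular,
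\[
\PP(\chi_\lambda\ge k)\le Cq^k,\qquad|\EE\chi_\lambda-\EE\chi|\le C\,(g(\lambda)+1)\,q^{g(\lambda)} .
\]
\end{lemma}

\begin{proof}
A tableau is determined by the multiset of entries larger than $1$ in its first row and by the remaining rows, whose entries are at least $2$. Sample these two objects independently with their weights, and condition on their forming a tableau of shape $\lambda'$. Before conditioning, the size of the multiset has the law of $\chi$. If this size is at most $g(\lambda)$, only ones stand above the second row, and the condition holds. The bounds follow because $\PP(\chi=0)>0$.
\end{proof}

\begin{lemma}\label{lem:gap}
For all $k\ge1$ and $r\ge0$, we have $\PP(g(\lambda^k)=r)\le(r+1)^2\,\PP(g(\lambda^k)=0)$.
\end{lemma}

\begin{proof}
The law of $\lambda=\lambda^k$ is proportional to $u^{|\lambda|}s_\lambda(1^k)s_\lambda(1^m)$. Condition on $\lambda_3',\lambda_4',\dots$, choose $L\ge3$ with $\lambda_L'=0$, and set $l_j=\lambda_j'-j$. The dimension formula, written in terms of columns, reads
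\[
s_\lambda(1^k)=c_{k,L}\prod_{i<j\le L}(l_i-l_j)\prod_{j\le L}\frac1{(k-1-l_j)!\,(L+l_j)!}.
\]
So the pair $l_1>l_2$ has weight $(l_1-l_2)^2w(l_1)w(l_2)$, where
\[
w(l)=\frac{u^l\prod_{j=3}^L(l-l_j)^2}{(k-1-l)!\,(m-1-l)!\,(L+l)!^2}\,\ind_{\{l_3<l<\min(k,m)\}}
\]
is log-concave. The sequence $d\mapsto\sum_lw(l)w(l+d)$ is then even and log-concave, and hence nonincreasing for $d\ge0$. Since $l_1-l_2=g(\lambda)+1$, the claim follows.
\end{proof}

The next lemma expresses the probability of a zero gap through TASEP alone. For $x\ge0$, we write $\ind_{100*}$, $\ind_{*10*}$, and so on, for the indicators of patterns of $\eta_t^0$ on the sites $x-1,x,x+1,x+2$. A star stands for an arbitrary value.

\begin{lemma}\label{lem:contact}
The limit $\tau_t(x)=\lim_{m\to\infty}\PP(g(\lambda^{m+x})=0)$ exists and is even in $x$. For $x\ge0$, put $H=h_t^0(x)$ and $f(k)=1/((k+1)(k+1+x))$. Then
\begin{equation}\label{eq:contact}
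\tau_t(x)=\PP(H=0)+t^2\,\EE\bigl[f(H)\,(\ind_{*10*}-\ind_{100*}-\ind_{*110})\bigr].
\end{equation}
\end{lemma}

\begin{proof}
Let $x\ge0$ and $\lambda=\lambda^{m+x}$. The set $\{\lambda_i+m-i\}_{i\le m}\subset\NN$ is a Meixner ensemble. The two smallest points of its complement are $m-\lambda_1'$ and $m-\lambda_2'+1$. By \cite[Section~6]{BorodinOlshanski}, this set converges to the discrete Laguerre ensemble. This is the determinantal process $\mathcal X$ on $\NN$ with kernel
\[
M_{ij}=\int_0^t\mathcal P_i(s)\mathcal P_j(s)\,s^xe^{-s}\,ds,
\]
where the $\mathcal P_i$ are the orthonormal polynomials for the weight $s^xe^{-s}$ on $(0,\infty)$. The complement of $\mathcal X$ is infinite. Hence $\tau_t(x)$ exists and is the probability that its two smallest points are adjacent. Interchanging the two Schur functions gives the same limit for $-x$.

Let $M_S$ be the submatrix indexed by $S$. Put $\Phi_b=\det M_{[0,b)}$ and $\widetilde\Phi_b=\det M_{[0,b-1)\cup\{b\}}$. By inclusion--exclusion,
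\begin{equation}\label{eq:incl-excl}
\tau_t(x)=\sum_{b\ge1}\bigl(\Phi_{b-1}-\Phi_b-\widetilde\Phi_b+\Phi_{b+1}\bigr).
\end{equation}
Let $(s_1,\dots,s_b)$ have density proportional to $\prod_{i<j}(s_i-s_j)^2\prod_is_i^xe^{-s_i}$. By homogeneity, $\Sigma=\sum s_i$ has a Gamma law with mean and variance $e_b=b(b+x)$. The Andr\'eief identity gives
\[
\Phi_b(t)=\PP(\max_is_i\le t),\qquad
\widetilde\Phi_b(t)=\EE\Bigl[\frac{(\Sigma-e_b)^2}{e_b}\,\ind_{\{\max_is_i\le t\}}\Bigr].
\]
For the second formula, note that the ratio of the determinants $\det[\mathcal P_i(s_j)]$ for the two index sets is a symmetric polynomial of degree one with mean zero and variance one. By scaling,
\[
\EE\bigl[e^{-(r-1)(\Sigma-e_b)}\ind_{\{\max_is_i\le t\}}\bigr]=e^{(r-1)e_b}r^{-e_b}\Phi_b(rt).
\]
Differentiating twice at $r=1$ gives $\widetilde\Phi_b=\Phi_b+t^2\Phi_b''/e_b$. Now \eqref{eq:incl-excl} becomes
\[
\tau_t(x)=1-\Phi_1-t^2\sum_{b\ge1}\Phi_b''/e_b .
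\]
By \cite{Johansson}, $\Phi_b(t)=\PP(H\ge b)$. Applying the TASEP generator twice, we get
\[
\Phi_b'=\EE[\ind_{\{H=b-1\}}\ind_{*10*}],\qquad
\Phi_b''=\EE[\ind_{\{H=b-1\}}(\ind_{100*}+\ind_{*110}-\ind_{*10*})].
\]
This proves \eqref{eq:contact}.
\end{proof}

\begin{lemma}\label{lem:contact-sum}
For every $0<a<1$, we have $\sup_{t>0}\sum_{|x|\le at}\tau_t(x)<\infty$.
\end{lemma}

\begin{proof}
Let $t\ge1$ and $0\le x\le at$, and let $\mu$ be the law of $\eta_t^0$. We have
\[
\ind_{*10*}-\ind_{100*}-\ind_{*110}
=(\ind_{010*}-\ind_{100*})+(\ind_{1101}-\ind_{1110})+(\ind_{1100}-\ind_{0110}).
\]
The jumps $100*\to010*$ and $1110\to1101$ preserve $H$, and by Lemma~\ref{lem:monotone} they do not increase $\mu$. So the first two brackets give nonpositive contributions to \eqref{eq:contact}.

For $\eta$ with the pattern $1100$, let $\eta'$ be the result of the two jumps $1100\to1010\to0110$. They raise $H$ by one, and $\mu(\eta')\le\mu(\eta)$. The expectation involving the third bracket equals
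\begin{equation}\label{eq:third}
\sum_\eta\Bigl[f(H)\bigl(\mu(\eta)-\mu(\eta')\bigr)+\bigl(f(H)-f(H+1)\bigr)\mu(\eta')\Bigr],\qquad H=h_\eta(x).
\end{equation}
Put $\varrho(y)=\EE\eta_t^0(y)$. A jump across the bond $(y,y+1)$ decreases $\mu$ by a nonnegative amount. Summed over all configurations with $10$ on this bond, these amounts give $\PP(10)-\PP(01)=\varrho(y)-\varrho(y+1)$. Hence
\[
\sum_\eta\bigl(\mu(\eta)-\mu(\eta')\bigr)\le\varrho(x-1)-\varrho(x+1).
\]
By \eqref{eq:LD} for TASEP, $H\ge t\hh(a)/2$ outside an event of probability $Ce^{-ct}$. For such $H$ we have $f(H)\le Ct^{-2}$ and $f(H)-f(H+1)\le Ct^{-3}$. Inserting this into \eqref{eq:third}, we obtain
\[
\tau_t(x)\le C\bigl(\varrho(x-1)-\varrho(x+1)\bigr)+C/t .
\]
The first term telescopes when we sum over $x$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:coupling}}

Take the coupling of Theorem~\ref{thm:schur}, and put $\omega_k^0=\ell(\lambda^k)-\ell(\lambda^{k-1})\in\{0,1\}$. By Lemma~\ref{lem:chi}, $\PP(\chi_\lambda\ne0)\le1-(q;q)_\infty$. Letting $q\to0$ in Theorem~\ref{thm:schur}, we see that $\omega^0$ has the six-vertex law with $q=0$.

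Since $\omega_k^0$ is a function of $\Lambda$,
\[
\PP(\omega_k\ne\omega_k^0\mid\Lambda)=\bigl|\EE[\omega_k\mid\Lambda]-\omega_k^0\bigr|
=\bigl|\EE\chi_{\lambda^k}-\EE\chi_{\lambda^{k-1}}\bigr|,
\]
where the last two expectations are taken with the shapes fixed. Lemmas~\ref{lem:chi} and~\ref{lem:gap} give
\begin{equation}\label{eq:one-site}
\PP(\omega_k\ne\omega_k^0)\le C\bigl(\PP(g(\lambda^k)=0)+\PP(g(\lambda^{k-1})=0)\bigr)\sum_{r\ge0}(r+1)^3q^r .
\end{equation}

As $m\to\infty$, we have $b_i\to0$ and $mb_i\to t/\gamma$. By Aggarwal~\cite{Aggarwal}, in this limit the function $x\mapsto m-\sum_{i\le m+x}\omega_i$ converges to $h_t^q$ in finite-dimensional distributions. The same function built from $\omega^0$ converges to $h_t^0$. Take a subsequential limit of their joint law. Given $\Lambda$, their difference at $x$ has the law of $\chi_{\lambda^{m+x}}$. This gives $h_t^q\ge h_t^0$ and \eqref{eq:height-tail}. By \eqref{eq:one-site},
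\[
\PP(\eta_t^q(y)\ne\eta_t^0(y))\le C(\tau_t(y)+\tau_t(y-1)),
\]
and \eqref{eq:hamming} follows from Lemma~\ref{lem:contact-sum}. \qed

\begin{remark}\label{rem:edge}
The two processes can be told apart at the edge of the fan. Let $x=\lfloor t\rfloor$. By Lemma~\ref{lem:chi}, $\PP(\chi_\lambda=1)\ge\PP(\chi=1)$ when $g(\lambda)\ge1$. In the notation of Lemma~\ref{lem:contact},
\[
\PP(h_t^0(x)=0)-\PP(h_t^q(x)=0)\ge\PP(\chi=1)\,\PP(0\notin\mathcal X,\ 1\in\mathcal X)\ge\PP(\chi=1)\,M_{01}^2 .
\]
Here $M_{01}^2=(t^{x+1}e^{-t}/x!)^2/(x+1)\to1/(2\pi)$. Thus, for $q>0$, the conclusion of Theorem~\ref{thm:intro-main} fails for the window $[-t,t]$.
\end{remark}

\section{Bounded modifications of a configuration}\label{sec:tolerance}

In this section $0\le q<1$.

\subsection{Statement of the result}

For $|v|<1$ put
\[
z(v)=\frac{\rho(v)}{1-\rho(v)}=\frac{1-v}{1+v}.
\]
Let $I_t=[y_-,y_+]$ be integer intervals with $y_-/t\to a$ and $y_+/t\to b$, where $-1<a<b<1$. A height function on $I_t$ is a map $X:I_t\to\ZZ$ with $X(y-1)-X(y)\in\{0,1\}$. Let $\|X-X'\|$ be the sum of $|X(y_+)-X'(y_+)|$ and the number of increments in which $X$ and $X'$ differ. Set
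\[
\mathcal L(X)=\sum_{y_-<y\le y_+}\bigl(X(y-1)-X(y)\bigr)\log z(y/t).
\]

\begin{definition}\label{def:tolerant}
A family of laws $\mathsf m_t$ of height functions on $I_t$ is \emph{tolerant} if, for all $M,\eps>0$, a sample $X$ from $\mathsf m_t$ w.h.p.\ satisfies
\[
\mathsf m_t(X')\ge(1-\eps)\,e^{\mathcal L(X')-\mathcal L(X)}\,\mathsf m_t(X)
\qquad\text{for all $X'$ with }\|X'-X\|\le M .
\]
\end{definition}

This is a sharp form of insertion and deletion tolerance; compare Holroyd--Soo~\cite{HolroydSoo}. The bound must hold for all $X'$ at once, since the discrepancies in Theorem~\ref{thm:coupling} need not lie at typical sites.

\begin{definition}
A probability measure $\mu_0$ on $\Omega$ is \emph{regular} if $\mu_0=W\nu$ for a finitely supported $\nu\ge0$, and both $\mu_0$ and $\nu$ are nonincreasing.
\end{definition}

The point mass $\delta_\step=W\delta_\step$ is regular.

\begin{theorem}\label{thm:tolerant}
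If $\mu_0$ is regular and $\eta$ has law $\mu_0P_t$, then the laws of $h_\eta|_{I_t}$ are tolerant.
\end{theorem}

For the rest of the section we fix a regular $\mu_0=W\nu$ and put $\mu=\mu_0P_t$ and $\mu'=\nu P_t$. Both are nonincreasing by Lemma~\ref{lem:monotone}. The total mass of $\mu'$ is at most one, since $\nu\le W\nu$. The basic coupling with the step shows that \eqref{eq:LD} also holds under $\mu$.

\subsection{The second path}

Let $(U_y)_{y\in\ZZ}$ be i.i.d.\ with $\PP(U_y\ge k)=q^k$ for $k\ge0$. For $\eta,\xi\in\Omega$, define the \emph{slack} at $y$ by
\[
\mathsf r(y)=\begin{cases}h_\xi(y)-h_\eta(y)-1-U_y,&\eta(y)=1,\ \xi(y)=0,\\+\infty,&\text{otherwise.}\end{cases}
\]
By \eqref{eq:W}, $W(\eta,\xi)$ is the probability that all slacks are nonnegative. By \eqref{eq:intertwining},
\begin{equation}\label{eq:two-line}
\bP(\eta,\xi,dU)=e^{-t}\,\mu'(\xi)\,\ind_{\{\mathsf r(y)\ge0\text{ for all }y\}}\,\PP(dU)
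\end{equation}
is a probability measure under which $\eta$ has law $\mu$. The weight $W$ is the Hall--Littlewood Gibbs interaction of \cite{CorwinDimitrov}, which here comes from the duality.

\begin{lemma}\label{lem:apriori}
For $0<v<1$ and $k\ge0$, the following quantities are $o(t)$ in $\bP$-probability:
\[
\sup_{|y|\le vt}|h_\eta(y)-t\hh(y/t)|,\qquad
\sup_{|y|\le vt}\bigl(h_\xi(y)-h_\eta(y)\bigr),
\]
\[
\#\{|y|\le vt:\ h_\xi(y)-h_\eta(y)-U_y\le k\}.
\]
\end{lemma}

\begin{proof}
The first statement is \eqref{eq:LD}.

Suppose that the second fails. The gap $h_\xi-h_\eta$ is $1$-Lipschitz. So, along a subsequence, there are $\delta>0$ and a deterministic interval $J\subset[-vt,vt]$ of $\lfloor\delta t\rfloor$ sites such that the gap at the right end of $J$ exceeds $2\delta t$ with probability bounded below. This event is determined by $\xi$ and by $\eta$ outside $J$. On it, the conditional law of $\eta|_J$ is uniform among the configurations with the prescribed number of particles, up to a factor $1+O(tq^{\delta t})$. The two halves of $J$ then contain the same number of particles up to $o(t)$. This contradicts \eqref{eq:LD}, since $\rho$ is strictly decreasing on $(-1,1)$.

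We turn to the third statement. Given $\eta$ and $\xi$, each $U_y$ is stochastically smaller than it is under $\PP$. So it suffices to show, for all $k$ and $\delta>0$, that $\bP(\eta\in A_\xi)\to0$. Here $A_\xi$ is the set of $\eta$ with $0\le h_\xi-h_\eta\le k$ on at least $\delta t$ sites of $[-vt,vt]$.

Let $0<\eps<(1-v)/2$ and $L=2/\gamma$. Let $\pi$ be the product measure on $[-Lt,Lt]$ whose densities are $\rho(y/t)$, truncated to $[\eps,1-\eps]$. Under $\pi$, the height function read from right to left has independent increments, and these are uniformly nondegenerate in $[-vt,vt]$. Take a block of $n$ sites there, and condition on everything to its right. The expected number of its sites with $0\le h_\xi-h_\eta\le k$ is then at most $C(k+1)\sqrt n$. Taking $n$ large and applying Azuma's inequality to consecutive blocks, we get $\pi(A_\xi)\le e^{-ct}$ for large $t$. The constant $c$ depends neither on $\xi$ nor on $\eps$.

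Let $\mathcal N$ be the set of $\eta$ that agree with $\step$ outside $[-Lt,Lt]$ and satisfy $\pi(\eta)\ge e^{-(1+c/2)t}$. We have
\[
-\int_{-1}^1\bigl(\rho\log\rho+(1-\rho)\log(1-\rho)\bigr)=1 .
\]
Moreover, the rightmost particle and the leftmost hole move outward at rate at most one. Together with \eqref{eq:LD}, this shows that $\mu(\mathcal N)\to1$ if $\eps$ is small. Finally, by \eqref{eq:two-line},
\[
\bP(\eta\in\mathcal N\cap A_\xi)\le e^{-t}\sup_\xi\#(\mathcal N\cap A_\xi)
\le e^{-t}e^{(1+c/2)t}e^{-ct}\longrightarrow0 .\qedhere
\]
\end{proof}

By a diagonal argument, we can fix integers $l=l_t\to\infty$ with $l=o(t)$ such that all quantities in Lemma~\ref{lem:apriori} are $o(l)$ in probability, for all $v$ and $k$.

\subsection{Shifts}

A \emph{grid} is a sequence $-1<v_0<\dots<v_n<1$. Its \emph{ramps} are the intervals $R_i=\lfloor v_it\rfloor+[1,l]$. Its \emph{block} $B_i$, for $1\le i\le n$, consists of the sites between $R_{i-1}$ and $R_i$. Put
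\[
\theta_i=z(v_i)/z(v_{i-1})\in(0,1),\qquad\theta^\phi=\prod_{i=1}^n\theta_i^{\phi_i}\quad\text{for }\phi\in\ZZ^n .
\]

An \emph{ordered configuration} $\widehat\eta$ is a configuration $\eta$ together with a linear order on the sites of each ramp in which the particles precede the holes. If $R_i$ contains $n_i$ particles, a uniformly chosen ordering has probability
\[
\mathsf o(\eta)=\prod_{i=0}^n\frac1{n_i!\,(l-n_i)!}.
\]
We extend $\bP$ by ordering $\eta$ and $\xi$ uniformly and independently. This multiplies \eqref{eq:two-line} by $\mathsf o(\eta)\mathsf o(\xi)$.

For $\phi\in\ZZ^n$, put $\phi_0=\phi_{n+1}=0$. The shift $T_\phi$ keeps the orders and replaces each $n_i$ by $n_i+\phi_i-\phi_{i+1}$. It is injective where it is defined. It raises the height by $\phi_i$ on $B_i$, and by amounts between $\phi_i$ and $\phi_{i+1}$ on $R_i$. Elsewhere the height does not change.

For fixed $\phi$, the following holds w.h.p., whether $T_\phi$ is applied to $\widehat\eta$ or to $\widehat\xi$.
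\begin{itemize}
\item[(S1)] The shift is defined, and it multiplies $\mathsf o$ by $(1+o(1))\,\theta^{-\phi}$.
\item[(S2)] At every site whose occupation is changed, the slack after the shift is nonnegative.
\end{itemize}
Indeed, $n_i/l\to\rho(v_i)$ for both paths. So adding a particle to $R_i$ multiplies $\mathsf o$ by $(l-n_i)/(n_i+1)\to1/z(v_i)$, which gives (S1). The changed sites are uniform among the particles or the holes of a ramp. All but $o(l)$ of these sites have $h_\xi-h_\eta-U>\|\phi\|_\infty$, which gives (S2). At all other sites the slack changes only through the height.

Let $S_i=\min_{y\in B_i}\mathsf r(y)$ and $S=(S_1,\dots,S_n)$. Inequalities between vectors are coordinatewise.

\begin{lemma}\label{lem:geometric}
The minimal slack on the ramps tends to infinity in probability, and $\bP(S\ge\phi)\to\theta^\phi$ for all $\phi\ge0$. Thus the $S_i$ converge to independent geometric variables.
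\end{lemma}

\begin{proof}
Apply $T_{-\phi}$ to $\widehat\eta$ on the event where (S1) and (S2) hold. All slacks stay nonnegative, the image lies in $\{S\ge\phi\}$, and the weight is multiplied by $(1+o(1))\theta^\phi$. Hence $\bP(S\ge\phi)\ge\theta^\phi-o(1)$.

Use this bound for the grid $(v_i-\delta,v_i+\delta)$, whose only block contains $R_i$, and let $\delta\to0$. This proves the statement about the ramps.

Consequently, on $\{S\ge\phi\}$ the shift $T_\phi$ of $\widehat\eta$ keeps all slacks nonnegative, outside an event of probability $o(1)$. It multiplies the weight by $(1+o(1))\theta^{-\phi}$. Hence $\theta^{-\phi}\bP(S\ge\phi)\le1+o(1)$.
\end{proof}

The next lemma is the main step of the section. It says that the first path carries no information about these events.

\begin{lemma}\label{lem:independent}
For every $\phi\ge0$, we have $\bP(S\ge\phi\mid\widehat\eta)\to\theta^\phi$ in probability.
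\end{lemma}

\begin{proof}
It suffices to show that
\begin{equation}\label{eq:indep}
\bP(E_t,\ S\ge\phi)-\theta^\phi\,\bP(E_t)\longrightarrow0
\end{equation}
for arbitrary events $E_t$ determined by $\widehat\eta$. Refine the grid by adding interior points, and give each new block the value of $\phi$ on the old block containing it. This does not change $\theta^\phi$. By Lemma~\ref{lem:geometric}, it changes $\{S\ge\phi\}$ by an event of probability $o(1)$. From now on $S$, $\theta$, $\phi$ and the ordering of $\xi$ refer to the refined grid. Put $p_i=1-\theta_i$. The sum $\sum_ip_i$ is at most $\log(z(v_0)/z(v_n))$, whatever the refinement.

Let $\pi(s)=\prod_ip_i\theta_i^{s_i}$ be the limit law of $S$, and let $\pi_\phi=\pi(\,\cdot\mid s\ge\phi)$. Passing to a subsequence, we may assume that
\[
\bP(E_t,\ S=s)\longrightarrow F(s)\,\pi(s)\quad\text{for all }s,\qquad0\le F\le1 .
\]
The left-hand side of \eqref{eq:indep} then tends to $\theta^\phi(\pi_\phi(F)-\pi(F))$.

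We claim that $F$ varies slowly. Let $e_i$ be the $i$th unit vector, let $s_i\ge1$, and apply $T_{-e_i}$ to $\widehat\xi$ on the event $E_t\cap\{S=s\}$. Outside an event of probability $o(1)$, all slacks stay nonnegative, and the image lies in $E_t\cap\{S=s-e_i\}$. The factor $\mu'(\xi)$ does not decrease, and $\mathsf o(\xi)$ is multiplied by $\theta_i+o(1)$. Hence
\[
F(s-e_i)\,\pi(s-e_i)\ge\theta_iF(s)\,\pi(s),\qquad\text{that is,}\qquad F(s-e_i)\ge\theta_i^2F(s).
\]
The complement of $E_t$ gives the same inequality for $1-F$. Together they yield
\begin{equation}\label{eq:lipschitz}
|F(s)-F(s-e_i)|\le1-\theta_i^2\le2p_i .
\end{equation}

Fix an integer $L>\|\phi\|_\infty$, and assume that $\max_ip_i\le1/(2L)$. Let $\mathcal Q$ be the Markov kernel that replaces each coordinate $s_i<L$ by an independent sample from its $\pi$-law conditioned on $\{s_i<L\}$. Under $\pi_\phi$, coordinate $i$ is resampled with probability at most $Lp_i$. By \eqref{eq:lipschitz},
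\[
|\pi_\phi\mathcal Q(F)-\pi_\phi(F)|\le2L^2\sum_ip_i^2 .
\]
Both $\pi_\phi\mathcal Q$ and $\pi$ are product measures. Their $i$th factors have the same conditional laws on $\{s_i<L\}$ and on $\{s_i\ge L\}$. They give the latter set the probabilities $\theta_i^{L-\phi_i}$ and $\theta_i^L$. Bounding relative entropy by the $\chi^2$-divergence in each coordinate, we see that the relative entropy of $\pi_\phi\mathcal Q$ with respect to $\pi$ is at most
\[
\sum_i\frac{(\theta_i^{L-\phi_i}-\theta_i^L)^2}{\theta_i^L(1-\theta_i^L)}
\le C\sum_i\frac{\phi_i^2\,p_i}{L}\le\frac CL .
\]
Pinsker's inequality now gives
\[
|\pi_\phi(F)-\pi(F)|\le CL^2\max_ip_i+CL^{-1/2},
\]
with $C$ independent of $L$, of the refinement and of the subsequence. Choosing first $L$ large and then the refinement fine proves \eqref{eq:indep}.
\end{proof}

\begin{lemma}\label{lem:ratio}
For every grid and every $\phi\in\ZZ^n$, we have $\mu(T_\phi\widehat\eta)/\mu(\eta)\to\theta^\phi$ in probability. Here $\mu$ is evaluated on the underlying configuration.
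\end{lemma}

\begin{proof}
First let $\phi\ge0$. We saw in the proof of Lemma~\ref{lem:geometric} that there is an event $\mathcal E$, holding w.h.p., such that $T_\phi$ keeps all slacks nonnegative on $\mathcal E\cap\{S\ge\phi\}$. Integrating \eqref{eq:two-line} over $\xi$ and $U$, we get
\[
\mu(T_\phi\widehat\eta)\ge\mu(\eta)\,\bP(\mathcal E,\ S\ge\phi\mid\widehat\eta).
\]
Let $\widehat\mu=\mu\,\mathsf o$ be the law of $\widehat\eta$. By Lemma~\ref{lem:independent} and (S1), w.h.p.\ $\widehat\mu(T_\phi\widehat\eta)\ge(1-o(1))\widehat\mu(\widehat\eta)$.

Allow the counts $n_i$ to be arbitrary integers, and extend $\widehat\mu$ by zero. Then $T$ is an action of $\ZZ^n$ by bijections, and $\widehat\mu\circ T_\phi$ is a probability measure. The one-sided bound therefore implies $\|\widehat\mu\circ T_\phi-\widehat\mu\|_1\to0$. The vectors $\phi$ with this property form a group, so it holds for all $\phi$. Using (S1) once more gives the lemma.
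\end{proof}

\subsection{Proof of Theorem~\ref{thm:tolerant}}

We first work on the whole line. Fix $0<v<1$ and $M,\eps>0$. We claim that w.h.p.
\begin{equation}\label{eq:full-line}
\mu(\eta')\ge(1-\eps)\,\mu(\eta)\prod_{|y|\le vt}z(y/t)^{\eta'(y)-\eta(y)}
\end{equation}
for all $\eta'\in\Omega$ that differ from $\eta$ in at most $M$ sites, all lying in $[-vt,vt]$.

Choose a grid with $v_0<-v$ and $v_n>v$. Given $\eta'$, put $d=h_{\eta'}-h_\eta$, and let $\phi_i$ be the maximum of $d$ on $R_{i-1}\cup B_i\cup R_i$. Then $\|\phi\|_\infty\le M$, and the height function of $T_\phi\widehat\eta$ lies above that of $\eta'$. There are finitely many such $\phi$. By the monotonicity of $\mu$ and Lemma~\ref{lem:ratio}, w.h.p.
\[
\mu(\eta')\ge\mu(T_\phi\widehat\eta)\ge(1-\eps/2)\,\theta^\phi\mu(\eta)
\]
for all $\eta'$ at once. Summation by parts shows that the logarithm of the product in \eqref{eq:full-line} is
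\[
\sum_yd(y)\log\frac{z((y+1)/t)}{z(y/t)} .
\]
We have $d\equiv\phi_i$ on all but at most $2M$ of the sets $R_{i-1}\cup B_i\cup R_i$. So this sum differs from $\log\theta^\phi$ by at most $4M^2\max_i|\log\theta_i|+o(1)$. A fine enough grid gives \eqref{eq:full-line}.

We now pass to the window. Take $v>\max(|a|,|b|)$, and order $\eta$ on the two ramps $R_-=(y_--l,y_-]$ and $R_+=(y_+,y_++l]$. Let $\mathcal G$ be the event that \eqref{eq:full-line} holds with $3M$ in place of $M$, and that the particle densities on $R_-$ and $R_+$ are $\rho(a)+o(1)$ and $\rho(b)+o(1)$. By Markov's inequality, w.h.p.\ $X=h_\eta|_{I_t}$ satisfies $\mu(\mathcal G\mid X)\ge1-\eps$.

Fix such an $X$, let $\|X'-X\|\le M$, and put $d_\pm=X'(y_\pm)-X(y_\pm)$. Modify each ordered configuration in $\mathcal G$ with $h_\eta|_{I_t}=X$ as follows. Replace its values on $(y_-,y_+]$ by those prescribed by $X'$. Then, keeping the orders, add $d_+$ particles to $R_+$ and remove $d_-$ particles from $R_-$. This map is injective, it changes at most $3M$ sites, and its image consists of elements of $\Omega$ with height function $X'$ on $I_t$.

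The changes in the ramps contribute $(1+o(1))z(b)^{d_+}z(a)^{-d_-}$ to the product in \eqref{eq:full-line}. They multiply $\mathsf o$ by the inverse of this factor, up to $1+o(1)$. Summing over the ordered configurations, we get
\[
\mathsf m_t(X')\ge(1-\eps)^2(1-o(1))\,e^{\mathcal L(X')-\mathcal L(X)}\,\mathsf m_t(X),
\]
where $\mathsf m_t$ is the law of $h_\eta|_{I_t}$. Since $\eps$ is arbitrary, the theorem follows. \qed

\section{The rarefaction fan for general initial configurations}\label{sec:fan}

\subsection{Statement of the result}

\begin{theorem}\label{thm:main}
Let $0\le q<1$, let $\zeta$ satisfy \eqref{eq:densities}, and let $I_t=[at,bt]\cap\ZZ$ with $1-2p_L<a<b<1-2p_R$. Then
$\TV\bigl(h_t^{q,\zeta}|_{I_t},\,h_t^0|_{I_t}\bigr)\to0$ as $t\to\infty$.
\end{theorem}

By dominated convergence, the same holds for a random $\zeta$ that satisfies \eqref{eq:densities} almost surely.

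\subsection{Finite perturbations of the step}

\begin{lemma}\label{lem:comparison}
Let $X_t,X_t'$ be random height functions on $I_t$, defined on a common probability space. Suppose that their laws $\mathsf m_t,\mathsf m_t'$ are tolerant and that $\|X_t-X_t'\|$ is tight. Then $\TV(X_t,X_t')\to0$.
\end{lemma}

\begin{proof}
We drop the subscript $t$ and put $\psi=\mathsf m/(\mathsf m+\mathsf m')$. By the Cauchy--Schwarz inequality,
\[
\EE[\psi(X)-\psi(X')]=\frac12\sum\frac{(\mathsf m-\mathsf m')^2}{\mathsf m+\mathsf m'}\ge\TV(X,X')^2 .
\]
On the event $\|X-X'\|\le M$, apply Definition~\ref{def:tolerant} to $\mathsf m$ at $X$ and to $\mathsf m'$ at $X'$, and multiply the two bounds. The factors involving $\mathcal L$ cancel. Outside an event of probability $o(1)$, we obtain
\[
\mathsf m(X')\,\mathsf m'(X)\ge(1-\eps)^2\,\mathsf m(X)\,\mathsf m'(X').
\]
This implies $\psi(X')\ge(1-\eps)^2\psi(X)$. Therefore
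\[
\TV(X,X')^2\le2\eps+\PP(\|X-X'\|>M)+o(1),
\]
and $\eps$ and $M$ are arbitrary.
\end{proof}

\begin{lemma}\label{lem:span}
Every point mass on $\Omega$ is a finite linear combination of regular measures.
\end{lemma}

\begin{proof}
Let $A\subset\Omega$ be finite, nonempty and closed downwards, and put $\nu_A(\eta)=\eps^{|\eta|}\ind_A(\eta)$. Since $W$ is triangular with ones on the diagonal,
\[
W\nu_A(\eta)=\eps^{|\eta|}(1+O(\eps))\ind_A(\eta).
\]
For small $\eps$, this is a multiple of a regular measure. For $\kappa\ne\step$, take $A=\{\eta:\eta\le\kappa\}$ and $A\setminus\{\kappa\}$ with the same $\eps$, and subtract. This shows that $W\delta_\kappa$ lies in the span of the regular measures. By triangularity and induction on $|\kappa|$, so does $\delta_\kappa$.
\end{proof}

\begin{lemma}\label{lem:finite}
Theorem~\ref{thm:main} holds if $\zeta$ differs from $\step$ at finitely many sites.
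\end{lemma}

\begin{proof}
The initial height function is $h_\kappa(\cdot-j)+j'$ for some $\kappa\in\Omega$ and $j,j'\in\ZZ$. Let $\mu_0$ be regular, let $\eta$ have law $\mu_0P_t$, and let $X_t$ be the restriction of $h_\eta(\cdot-j)+j'$ to $I_t$. Its law is tolerant by Theorem~\ref{thm:tolerant} for the intervals $I_t-j$, because $z((y-j)/t)/z(y/t)\to1$ uniformly on $I_t$. The law of $h_t^0|_{I_t}$ is tolerant by the same theorem with $q=0$ and $\mu_0=\delta_\step$.

Under the basic coupling, $\|X_t-h_t^q|_{I_t}\|$ is bounded uniformly in $t$. Under the coupling of Theorem~\ref{thm:coupling}, $\|h_t^q|_{I_t}-h_t^0|_{I_t}\|$ is tight. Gluing the two couplings and applying Lemma~\ref{lem:comparison}, we get $\TV(X_t,h_t^0|_{I_t})\to0$.

The law of $X_t$ depends linearly on $\mu_0$. By Lemma~\ref{lem:span}, $\delta_\kappa$ is a fixed linear combination of regular measures, and the coefficients necessarily sum to one. The conclusion therefore holds for $\mu_0=\delta_\kappa$.
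\end{proof}

\subsection{Localization}

It remains to show that distant parts of $\zeta$ do not affect the interior of the fan. As in \cite[Section~6]{BD}, we use the negative drift of a discrepancy path. Here we need an estimate in expectation, and we derive it from Lemma~\ref{lem:monotone}.

\begin{lemma}\label{lem:localization}
Assume the first inequality in \eqref{eq:densities}, and let $1-2p_L<a<1$. Let $\zeta'$ be obtained from $\zeta$ by filling all sites $y<-L$. Under the basic coupling,
\[
\limsup_{t\to\infty}\PP\bigl(h_t^{q,\zeta}(y)\ne h_t^{q,\zeta'}(y)\text{ for some }y\ge at\bigr)\le\eps_L .
\]
Here $\eps_L\to0$ as $L\to\infty$, and $\eps_L$ does not depend on the values of $\zeta$ at nonnegative sites.
\end{lemma}

\begin{proof}
Put $x=\lfloor at\rfloor$. The height difference at $y$ is the number of discrepancies to the right of $y$. So it suffices to bound the mean of the number $\mathcal D$ of discrepancies to the right of $x$. Let $\eta=\eta_t^q(\cdot-x)$ and
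\[
G_j=\sum_{y=-j}^{-1}\bigl(1-\eta(y)-\zeta(y)\bigr).
\]
We claim that
\begin{equation}\label{eq:discrepancies}
\EE\mathcal D\le\EE\sum_{j\ge L}\bigl(1-\eta(-j-1)\bigr)\,q^{\max(-G_j,0)} .
\end{equation}

First run all processes on a large finite interval. By \eqref{eq:duality} with $\xi=\ind_{\{\cdot>x\}}$, the number of holes to the right of $x$ in the process started from $\zeta$ has the law of $\distq(\zeta,1-\eta)$. Hence
\[
\EE\mathcal D=\EE\distq(\zeta,1-\eta)-\EE\distq(\zeta',1-\eta).
\]
The two paths agree up to and including the site $-L$, and the second has no up-steps afterwards. So the difference is the expected number of increases of the first scan at the sites $-j-1$ with $j\ge L$. Such an increase requires $\eta(-j-1)=0$. Just before this site is read, the scan exceeds the path by at least $\max(-G_j,0)$. This proves \eqref{eq:discrepancies} on a finite interval.

Now let the interval grow. On the left-hand side we use Fatou's lemma. The sum on the right-hand side is at most the number of holes of $\eta$ at negative sites. This number is at most $|x|$ plus a Poisson variable of mean $t/\gamma$, so dominated convergence applies.

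To estimate $G_j$, define $\delta>0$ by $4\delta=p_L-(1-a)/2$. Put $J_j=[-j,-1]$ and $J'=[0,\delta t]$. The macroscopic density of holes of $\eta$ on $(-\infty,\delta t]$ is at most $(1-a+\delta)/2$. By \eqref{eq:LD}, there is an event $\mathcal B$ with $\PP(\mathcal B)\le Ce^{-ct}$ outside which the fraction of holes in $J_j\cup J'$ is at most $p_L-3\delta$ for all $j$.

Condition on $\eta$ outside $J_j\cup J'$. This fixes the number of holes inside. By Lemma~\ref{lem:monotone}, moving a particle from $J'$ to $J_j$ does not decrease the probability of a configuration. A uniformly chosen move of this kind sends the uniform law on configurations with $k+1$ holes in $J_j$ to the uniform law on those with $k$ holes. Hence the average probability of a configuration with $k$ holes in $J_j$ is nonincreasing in $k$. The number of holes in $J_j$ is therefore stochastically dominated by the corresponding hypergeometric variable. By Hoeffding's inequality~\cite{Hoeffding},
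\[
\PP\bigl(\mathcal B^c,\ \text{$\eta$ has at least $(p_L-2\delta)j$ holes in $J_j$}\bigr)\le e^{-2\delta^2j}.
\]
For large $j$, the configuration $\zeta$ has at least $(p_L-\delta)j$ particles in $J_j$. Thus $\PP(\mathcal B^c,\ G_j>-\delta j)\le e^{-2\delta^2j}$. For large $L$ and $t\ge1$, the bound \eqref{eq:discrepancies} now gives
\[
\EE\mathcal D\le\sum_{j\ge L}\bigl(q^{\delta j}+e^{-2\delta^2j}\bigr)+Ct\,\PP(\mathcal B)^{1/2},
\]
and the lemma follows.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

Fill all sites $y<-L$ of $\zeta$, and then empty all sites $y>L$. Call the result $\zeta_L$. Lemma~\ref{lem:localization} controls the first change on $[at,\infty)$. The dynamics is invariant under $\eta(y)\mapsto1-\eta(-y)$, so the same lemma controls the second change on $(-\infty,bt]$. Hence
\[
\lim_{L\to\infty}\limsup_{t\to\infty}\TV\bigl(h_t^{q,\zeta}|_{I_t},\,h_t^{q,\zeta_L}|_{I_t}\bigr)=0 .
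\]
For each $L$, Lemma~\ref{lem:finite} applies to $\zeta_L$. This completes the proof. \qed

\section{The distribution of a second-class particle}\label{sec:second}

Let $0<q<1$. We first recall the functional in \eqref{eq:BD}. Let $\eta$ equal one far to the left and zero far to the right. Let $D^-$ be the final value of the scan of the path with increments $1-\zeta(y)-\eta(y)$, read in the order $y=-1,-2,\dots$. Independently, let $D^+$ be the final value for the increments $\eta(y)+\zeta(y)-1$, read in the order $y=1,2,\dots$. Then
\[
\mathcal K_{q,\zeta}(\eta)=\EE\,K_q(D^-,D^+,\eta(0)),
\]
where
\[
K_q(h,r,1)=F_h(q^{r+1}),\qquad K_q(h,r,0)=(1-q^r)F_h(q^r),\qquad
F_h(w)=\sum_{k=0}^hw^k\prod_{j=0}^{k-1}(1-q^{j-h}).
\]
Formula \eqref{eq:BD} is \cite[Theorem~5.1]{BD}. The only property of the kernel that we need is $0\le K_q\le1$, which follows from \cite[Theorem~4.5]{BD}.

\begin{theorem}\label{thm:second}
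For every $0<\delta<1/2$,
\[
\lim_{t\to\infty}\ \sup_{\zeta\in\mathcal Z_{\delta,t}}\ \sup_{|x|\le(1-2\delta)t}
\Bigl|\PP\bigl(Q_\zeta(t/\gamma)\le x\bigr)-\EE\,\mathcal K_{q,\zeta}\bigl(\eta_t^0(\cdot-x)\bigr)\Bigr|=0 .
\]
\end{theorem}

\begin{proof}
Put $\eps=\delta^2/4$ and $J=[x-(1-\eps)t,\,x+(1-\eps)t]$. This interval contains the origin. Let $\mathcal K^J$ be defined like $\mathcal K_{q,\zeta}$, but with both scans stopped at the ends of $J$. It takes values in $[0,1]$ and depends only on the configuration in $J$. By Theorem~\ref{thm:main} for the step,
\[
\EE\,\mathcal K^J\bigl(\eta_t^q(\cdot-x)\bigr)-\EE\,\mathcal K^J\bigl(\eta_t^0(\cdot-x)\bigr)\longrightarrow0
\]
uniformly in $\zeta$ and $x$.

It remains to bound the effect of stopping the scans. Let $\eta$ be either $\eta_t^q(\cdot-x)$ or $\eta_t^0(\cdot-x)$, and put $y_0=\lfloor x-t+\delta t\rfloor<0$. By \eqref{eq:LD}, the number of holes of $\eta$ in $(-\infty,y_0]$ is w.h.p.\ $\delta^2t/4+o(t)$, and hence at most $\delta^2t/3$. Since $\zeta\in\mathcal Z_{\delta,t}$, the background has at least $3\delta^2t/4-O(1)$ particles between the left end of $J$ and $y_0$.

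It follows that, to the left of $J$, the left path stays at least $\delta^2t/3$ below the value it had just before $y_0$ was read. It also has at most $t$ up-steps there. So the left scan increases outside $J$ with conditional probability at most $tq^{\delta^2t/3}$. The right scan is treated in the same way, with particles and holes interchanged. All bounds are uniform in $\zeta$ and $x$, and the theorem follows from \eqref{eq:BD}.
\end{proof}

\end{document}
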